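\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{kor}[sat]{Corollary}
\newtheorem{prop}[sat]{Proposition}
\newtheorem*{sat*}{Theorem}
\theoremstyle{remark}
\newtheorem*{bem}{Remark}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\D}{\partial}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title[]{Common zeros of commuting vector fields in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a commuting family of smooth vector fields on a 3-manifold has a common zero in every relatively compact open set in which one of its members has non-zero Poincar\'e--Hopf index. For two vector fields this settles the smooth case of a conjecture of Bonatti and Santiago.
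\end{abstract}
\maketitle

\section{}
Let $U$ be a relatively compact open subset of a manifold and $X$ a vector field without zeros on $\D U$. If the Poincar\'e--Hopf index $\Ind(X,U)$ is not zero, then $X$ vanishes somewhere in $U$. It is much harder to decide whether such a zero can be shared by the vector fields which commute with $X$. Lima \cite{Lima} proved that commuting vector fields on a closed surface of non-zero Euler characteristic have a common zero. Bonatti \cite{Bonatti} obtained the same conclusion for two {\em real analytic} vector fields on a closed 4-manifold of non-zero Euler characteristic. In dimension 3 he proved a local version: if $X$ and $Y$ are analytic and commute, and $\Ind(X,U)\neq0$, then they have a common zero in $U$.

In \cite{BS}, Bonatti and Santiago conjecture that this last statement holds without analyticity, in fact for $C^1$ vector fields. They prove it when the set of points where $X$ and $Y$ are collinear is contained in a closed surface. Alvarez, Bonatti and Santiago \cite{ABS} prove it for $C^3$ vector fields under either of two hypotheses: that the periodic orbits of $Y$ along which $X$ and $Y$ are collinear are partially hyperbolic, or that the flow of $Y$ preserves a transverse plane field. To our knowledge the general case has remained open even for $C^\infty$ vector fields. The difficulty is that the collinearity locus can be a wild closed set, along which the dynamics is as degenerate as one likes.

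In this note we prove the conjecture for smooth, that is $C^\infty$, vector fields, and we allow any number of them:

\begin{sat}\label{sat1}
Let $\mathcal F$ be a family of pairwise commuting smooth vector fields on a 3-manifold $M$, and let $U\subset M$ be open and relatively compact. If some $X\in\mathcal F$ has no zeros on $\D U$ and satisfies $\Ind(X,U)\neq0$, then there is a point of $U$ at which every member of $\mathcal F$ vanishes.
\end{sat}

Here $M$ has no boundary. It need not be compact or orientable, and the vector fields need not be complete. For three or more vector fields we do not know of an earlier proof even in the analytic case.

A vector field which points inwards along the boundary of a compact 3-manifold $M$ has index $-\chi(M)$. We therefore get a version of Brouwer's theorem for commuting vector fields:

\begin{kor}
Let $M$ be a compact 3-manifold with boundary and with $\chi(M)\neq0$, for instance a ball. A commuting family of smooth vector fields on $M$ has a common zero as soon as one of its members points strictly inwards along $\D M$.\qed
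\end{kor}

Read in the other direction, the theorem is an obstruction to the existence of symmetries:

\begin{kor}
If a smooth vector field $X$ on a 3-manifold commutes with a smooth vector field without zeros, then $\Ind(X,U)=0$ whenever this index is defined.\qed
\end{kor}

\begin{bem}
The proof of Theorem \ref{sat1} uses only finitely many derivatives, and 40 are enough. It does not reach the $C^1$ or $C^3$ versions of the conjecture, about which we claim nothing.
\end{bem}

The plan of the proof resembles that of Souto's note \cite{Souto} on critical sets in $\BR^3$. There one controls a wild set through its complement: Sard's theorem confines the set to one level of a function, and the flow of a vector field from which an unwanted normal component has been removed gives the pieces of the complement a product structure. We treat the zero set $K$ of $X$ in a similar way. Sard's theorem puts $K$ into a level surface $S$ of a function. From a vector field commuting with $X$ we remove the component transverse to the levels, and we use the resulting flow to show that near $K$ the pieces of $S\setminus K$ are annuli. The index is then read off from these annuli.

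Several of the tools have been applied to this problem before. The ratio of two collinear vector fields, and the computation of the index by winding numbers of a normal component, appear in \cite{BS}. Sard's theorem is combined with the Denjoy--Schwartz theorem in \cite{ABS}, and Lemma \ref{lem-generic} below is in the spirit of that paper and of Molino and Turiel \cite{MT}. The main new step is Lemma \ref{lem-kopell}, which takes the place of hyperbolicity. It is modelled on Kopell's lemma \cite{Kopell} about commuting diffeomorphisms of an interval.

\section{}
We begin with the general facts that we need. The index $\Ind(X,U)$ is the algebraic number of zeros in $U$ of a small generic perturbation of $X$. It does not change if we perturb $X$ slightly or replace $U$ by a smaller neighborhood of the zeros of $X$ in $U$. Passing to a finite cover multiplies it by the degree of the cover. If $U$ is oriented and we write $X$ in a positive frame, then the index is the degree at $0$ of the resulting map $U\to\BR^3$.

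From the dynamics of flows on surfaces we use the following result \cite{Schwartz}:

\begin{sat*}[Denjoy--Schwartz]
A minimal set of a $C^2$ vector field on a closed connected surface is a zero, a closed orbit, or the whole surface.
\end{sat*}

A compact subset of any surface has a neighborhood which embeds in a closed surface, and we can cut off a vector field outside a smaller neighborhood. Since every non-empty compact invariant set contains a minimal set, we obtain:

\begin{lem}\label{lem-schwartz}
Let $F$ be a non-empty, compact and nowhere dense invariant set of a smooth vector field on a surface. If $F$ contains no zero, then it contains a closed orbit.\qed
\end{lem}

Angles in $\BR^2\setminus\{0\}$ will be measured in full turns. A linear equation $\dot\xi=H(t)\xi$ in $\BR^2$ with continuous 1-periodic coefficients has a {\em rotation number} $\rho\in\BR$, namely the translation number of the lifted map that it induces on the circle of directions. For every integer $q\ge1$, the angle gained by any non-zero solution in time $q$ differs from $q\rho$ by at most $1$. The number $\rho$ depends continuously on $H$. If there is a non-zero 1-periodic solution, then $\rho$ is its winding number.

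Let now $\fg$ be a finite dimensional vector space of pairwise commuting smooth vector fields on a 3-manifold $M$, and set $\fg(x)=\{Y(x)\mid Y\in\fg\}\subset T_xM$. At a zero $x$ of $X\in\fg$ we have the linearization $D_xX:T_xM\to T_xM$. The equation $[X,Y]=0$ gives
\begin{equation}\label{eq-kernel}
\fg(x)\subset\ker D_xX.
\end{equation}
It also implies that the zero set of $X$ is invariant under the local flow of every $Y\in\fg$.

\begin{lem}\label{lem-generic}
For a dense set of $X\in\fg$, every zero $x$ of $X$ has the following properties:
\begin{enumerate}
\item $\fg(x)\subset\im D_xX$, and in particular $\dim\fg(x)\le1$.
\item For every neighborhood $O$ of $x$, all elements of $\fg$ which are close enough to $X$ have a zero in $O$.
\end{enumerate}
\end{lem}

\begin{proof}
By Baire's theorem it suffices to show that each property fails only for $X$ in a meager set.

Fix a countable atlas. In each chart consider the map $e(X,x)=X(x)\in\BR^3$. For each subset of the three components of $e$, the points at which these components vanish and have independent differentials form a submanifold $\Sigma\subset\fg\times M$. Altogether we get countably many submanifolds. Every zero $(X,x)$ of $e$ lies on one of them for which $T_{(X,x)}\Sigma=\ker De$, as we see by choosing a maximal set of components with independent differentials. The critical values of each projection $\Sigma\to\fg$ form a $\sigma$-compact set, which has measure zero by Sard's theorem and is therefore meager. If $X$ is a regular value of all these projections and $X(x)=0$, then $\ker De$ projects onto $\fg$. This means that for each $Y\in\fg$ there is $\xi\in T_xM$ with $Y(x)+D_xX(\xi)=0$. So $\fg(x)\subset\im D_xX$, and together with \eqref{eq-kernel} this gives $2\dim\fg(x)\le3$.

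Next take a countable family of closed balls whose interiors form a basis of the topology of $M$. For each ball, the elements of $\fg$ which vanish somewhere in it form a closed set, and the frontier of this set is nowhere dense. Property (2) holds if $X$ lies in none of these frontiers.
\end{proof}

\section{}
The heart of the proof is an analysis near a circle of zeros. We carry it out in coordinates. In the next section we check that the coordinates exist.
\medskip

\noindent{\bf The model.} We work near the circle $\gamma=\BR/\BZ\times\{0\}$ in $\BR/\BZ\times\BR^2$, with coordinates $(t,y,s)$, and $D$ stands for the derivative with respect to $(y,s)$. We are given smooth $\BR^2$-valued functions $b=(b_1,b_2)$ and $v=(v_1,v_2)$ which vanish on $\gamma$ and satisfy
\begin{equation}\label{eq-model}
\D_tv+Dv\cdot b=Db\cdot v,\qquad b_2=\ell\cdot v
\end{equation}
for some smooth row vector $\ell$. We also assume that zeros persist:
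\begin{itemize}
\item[(P)] If $O$ is a neighborhood of a zero of $v$ on the level $\{s=0\}$, then $v$ has a zero in $O\cap\{s=\sigma\}$ for all $\sigma$ close enough to $0$.
\end{itemize}

The first equation in \eqref{eq-model} says that $v$ commutes with $\D_t+b$. Removing from the latter its component transverse to the levels of $s$, we get the vector field
$$W=\D_t+a,\qquad a=(b_1,0).$$
It does not commute with $v$. However, by \eqref{eq-model}, the derivative of $v$ along $W$ is still linear in $v$:
\begin{equation}\label{eq-linear}
Wv=Hv,\qquad\text{where }H\xi=Db\cdot\xi-(\ell\cdot\xi)\,\D_sv.
\end{equation}
In particular the zero set of $v$ is invariant under $W$.

The return map of $W$ to $\{t=0\}$ has the form $(y,s)\mapsto(p_s(y),s)$ with $p_s$ increasing. We write $p=p_0$ and
$$Z=\{y\mid v(0,y,0)=0\}.$$
The set $Z$ is closed and $p$-invariant, and it contains the fixed point $0$. For a fixed point $y$ of $p$, let $\rho(y)$ be the rotation number of $\dot\xi=H\xi$ along the closed orbit of $W$ through $(0,y,0)$. Finally, let $\Gamma_s(y)$ be the loop which follows $W$ from $(0,y,s)$ for time $1$ and then returns to its starting point along the $y$-direction. If $v$ has no zero on $\Gamma_0(y)$, we denote by $w(y)\in\BZ$ the winding number of $v$ along this loop. All values of $y$ and $s$ below are understood to be close to $0$.
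\medskip

\noindent{\bf Oscillation along a spiral.} Suppose that $W$ spirals towards a closed orbit. We show that $v$ cannot oscillate at the pace of the spiral unless it vanishes.

\begin{lem}\label{lem-kopell}
Let $y_\infty<y_*$ be such that $p(y_\infty)=y_\infty$ and $p(y)<y$ on $(y_\infty,y_*]$. For $s$ small, let $J_s$ be the connected component of $y_*$ in the set $\{y\in(y_\infty,y_*]\mid p_s(y)<y\}$. Suppose that there are $\delta>0$ and an integer $q\ge1$ such that
\begin{itemize}
\item[$(*)$] for $\vert s\vert\le\delta$, each of the functions $v_1(0,\cdot,s)$ and $v_2(0,\cdot,s)$ has a zero in every interval of the form $[p_s^q(y),y]$ contained in $J_s$.
\end{itemize}
Then $(y_\infty,y_*]\subset Z$.
\end{lem}

\begin{proof}
Fix $y_0\in(y_\infty,y_*]$ and set $y_j=p^j(y_0)$ and $g_j=y_j-y_{j+1}$. The $g_j$ are positive and have finite sum. There are therefore arbitrarily large $k$ for which
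$$m:=g_k=\min_{j\le k}g_j,$$
and $m\to0$ as $k\to\infty$. We consider only large $k$ with this property. The letter $C$ denotes positive constants which do not depend on $k$. We will prove that $v$ is flat at the scale $m$ near $(0,y_k,0)$, and that going back to $y_0$ costs only a fixed power of $m$.

We start with the flatness. For $y\in[y_{j+1},y_j]$ we have
$$y-p(y)=(y-y_{j+1})+(p(y_j)-p(y))\ge g_j/C.$$
Since $y-p(y)$ has a positive lower bound on $[y_0,y_*]$, it follows that $y-p(y)\ge m/C$ on all of $[y_k,y_*]$. Now $\vert p_s-p\vert\le C\vert s\vert$, so there is $\kappa>0$, independent of $k$, such that $[y_k,y_*]\subset J_s$ whenever $\vert s\vert\le\kappa m$. For these $s$ we also have $y_k-p_s(y_k)\le Cm$. Hence the 34 disjoint intervals
$$[\,p_s^{-2iq}(y_k),\,p_s^{-(2i+1)q}(y_k)\,],\qquad i=0,\dots,33,$$
lie within distance $Cm$ of $y_k$, and they are contained in $J_s$. By $(*)$, each component of $v(0,\cdot,s)$ has 34 distinct zeros within distance $Cm$ of $y_k$. The remainder formula for Lagrange interpolation gives
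$$\vert v(0,y,s)\vert\le Cm^{34}\qquad\text{for }\vert y-y_k\vert\le m,\ \vert s\vert\le\kappa m.$$
The second derivatives of $v$ are bounded. Taking difference quotients with step $m^{17}$, we conclude that
\begin{equation}\label{eq-flat}
\vert v\vert,\ \vert Dv\vert\le\epsilon:=Cm^{17}\qquad\text{at }(0,y_k,0).
\end{equation}

Consider next the orbit of $W$ which starts at $(0,y_0,0)$ and reaches $(0,y_k,0)$ at time $k$. Let $G(t,\tau)$ be the matrix which transports solutions of $\dot\xi=Da\cdot\xi$ along this orbit from time $\tau$ to time $t$. For integers $0\le i\le j\le k$ it is the derivative of an iterate of the return map, so
$$G(j,i)=\begin{pmatrix}\lambda_{ij}&\beta_{ij}\\0&1\end{pmatrix},\quad
\lambda_{ij}=(p^{j-i})'(y_i),\quad
\beta_{ij}=\sum_{l=i}^{j-1}\lambda_{l+1,j}\,\D_sp_s(y_l)\vert_{s=0}.$$
The function $\log p'$ is Lipschitz and $\sum g_l<\infty$. Thus $\log(p^{j-i})'$ varies by at most $C$ on $[y_{i+1},y_i]$, an interval which $p^{j-i}$ maps onto $[y_{j+1},y_j]$. It follows that $\lambda_{ij}$ agrees with $g_j/g_i$ up to a bounded factor, and so $m/C\le\lambda_{ij}\le C/m$. Moreover $km\le\sum g_l\le C$. Using that $\lambda_{l+1,j}/\lambda_{ij}=1/\lambda_{i,l+1}$, we see that both $\beta_{ij}$ and $\beta_{ij}/\lambda_{ij}$ are bounded in absolute value by $Cm^{-2}$. This bounds $G(j,i)$ and its inverse. Passing to non-integer times costs a bounded factor, and therefore
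\begin{equation}\label{eq-growth}
k\le\Lambda\quad\text{and}\quad\Vert G(t,\tau)\Vert\le\Lambda\ \text{ for all }t,\tau\in[0,k],\qquad\Lambda:=Cm^{-2}.
\end{equation}

It remains to transport \eqref{eq-flat} backwards. Set $E=Dv$. The second equation in \eqref{eq-model} gives $\vert b-a\vert\le C\vert v\vert$ and $\vert Db-Da\vert\le C(\vert v\vert+\vert E\vert)$. Differentiating the first one gives
$$(\D_t+b\cdot D)E=Db\cdot E-E\cdot Db+D^2b\cdot v.$$
Regarding $v$ and $E$ as functions of time along our orbit, we thus have
\begin{align*}
\dot v&=Da\cdot v+R_1,&\vert R_1\vert&\le C(\vert v\vert+\vert E\vert)\vert v\vert,\\
\dot E&=Da\cdot E-E\cdot Da+R_2,&\vert R_2\vert&\le C(\vert v\vert+\vert E\vert^2).
\end{align*}
By variation of constants,
\begin{align*}
v(t)&=G(t,k)v(k)-\int_t^kG(t,\tau)R_1(\tau)\,d\tau,\\
E(t)&=G(t,k)E(k)G(k,t)-\int_t^kG(t,\tau)R_2(\tau)G(\tau,t)\,d\tau.
\end{align*}
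We claim that the inequalities
\begin{equation}\label{eq-boot}
\vert v\vert\le2\Lambda\epsilon,\qquad\vert E\vert\le\Lambda^5\epsilon
\end{equation}
hold on $[0,k]$. They hold strictly at time $k$. If they hold on $[t,k]$, then \eqref{eq-flat} and \eqref{eq-growth} yield
$$\vert v(t)\vert\le\Lambda\epsilon\,(1+4C\Lambda^7\epsilon),\qquad
\vert E(t)\vert\le\Lambda^5\epsilon\,(\Lambda^{-3}+2C\Lambda^{-1}+C\Lambda^8\epsilon).$$
As $k\to\infty$ we have $\Lambda\to\infty$ and $\Lambda^8\epsilon\le Cm\to0$. So for large $k$ the inequalities \eqref{eq-boot} are strict at time $t$, and the claim follows by continuity. In particular $\vert v(0,y_0,0)\vert\le Cm^{15}$. Letting $k\to\infty$ we get $y_0\in Z$.
\end{proof}

There are two situations in which $(*)$ holds: when $v$ has a zero in the spiral, and when it has the wrong winding number. This leads to a dichotomy.

\begin{lem}\label{lem-dichotomy}
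Let $y_\infty\in Z$ be a fixed point of $p$, and let $J$ be an open interval with endpoint $y_\infty$ which contains no fixed point of $p$. After shrinking $J$ towards $y_\infty$, either $J\subset Z$, or $J\cap Z=\emptyset$ and $w=\rho(y_\infty)$ on $J$.
\end{lem}

\begin{proof}
Reversing $t$ or $y$ preserves our assumptions and changes the signs of both $w$ and $\rho$. We may thus assume that $J$ lies to the right of $y_\infty$ and that $p(y)<y$ on $J$.

Suppose first that there is a point $y'\in J\cap Z$, and choose $y_*\in(y_\infty,y')$. By (P) and the invariance of the zero set under $W$, the function $v(0,\cdot,s)$ has for each small $s$ a zero $y'(s)$, with $y'(s)\to y'$ as $s\to0$. For $s$ small, $p_s$ moves every point of $[y_*,y'(s)]$ to the left. Given $y\in J_s$, the forward $p_s$-orbit of $y'(s)$ must then reach or pass $y$, and its first point to do so lies in $[p_s(y),y]$. This orbit consists of zeros of $v$. So $(*)$ holds with $q=1$, and Lemma \ref{lem-kopell} gives the first alternative.

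Suppose now that $J\cap Z=\emptyset$. Then $w$ takes a constant value $w_0$ on $J$. Assume that $w_0$ differs from $\rho=\rho(y_\infty)$, and choose $q$ with $q\vert w_0-\rho\vert>3$. By continuity we can choose $y_*\in J$ so close to $y_\infty$, and then $\delta$ so small, that the following holds for $\vert s\vert\le\delta$:
\begin{itemize}
\item Along the orbit of $W$ through any point $(0,y,s)$ with $y\in[y_\infty,y_*]$, the angle gained in time $q$ by any non-zero solution of $\dot\xi=H\xi$ differs from $q\rho$ by at most $2$.
\item We have $p_s(y_*)<y_*$, and along $\Gamma_s(y_*)$ the map $v$ has no zeros and has winding number $w_0$.
\end{itemize}
Every point of $J_s$ is a forward iterate of a point of $[p_s(y_*),y_*]$. Hence $v$ has no zeros on the loops $\Gamma_s(y)$ with $y\in J_s$, and it has winding number $w_0$ along each of them. Let $[p_s^q(y),y]\subset J_s$ and add up the winding numbers along the loops $\Gamma_s(p_s^i(y))$ for $i=0,\dots,q-1$. We find that $qw_0$ is the sum of the angle gained by $v$ along an orbit segment of duration $q$ and the angle gained along the interval $[p_s^q(y),y]$. By \eqref{eq-linear} the first summand differs from $q\rho$ by at most $2$. So $v$ makes more than one full turn along the interval, and each of its components vanishes somewhere in it. Thus $(*)$ holds, and Lemma \ref{lem-kopell} contradicts $J\cap Z=\emptyset$.
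\end{proof}

\noindent{\bf The complement of the zeros.} We can now describe how the zeros of $v$ sit in the surface $S=\{s=0\}$. Let $K$ be the zero set of $v$ in $S$, and $\D K$ its frontier in $S$.

\begin{prop}\label{prop-annulus}
There are arbitrarily thin open annuli $A\subset S$ around $\gamma$ with the following properties:
\begin{enumerate}
\item $A\cap\D K$ is a union of closed orbits of $W$. If $\gamma\subset\D K$, then $\gamma$ is contained in a compact subset of $A\cap\D K$ which is open in $\D K$.
\item Along every loop in $A\setminus K$ which goes $d$ times around $A$, the winding number of $v$ is $d\cdot\rho(0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $y\in Z$ be close to $0$ and not fixed by $p$. Under either $p$ or $p^{-1}$, its iterates converge monotonically to a fixed point $y_\infty\in Z$ which lies between $0$ and $y$, possibly at $0$. On the corresponding side of $y_\infty$ the first alternative of Lemma \ref{lem-dichotomy} must hold. By invariance, $y$ is an interior point of $Z$. So near $0$ the frontier of $Z$ consists of fixed points, and near $\gamma$ the set $\D K$ is a union of closed orbits of $W$. These are disjoint graphs over the $t$-circle. Since the frontier of $Z$ is nowhere dense, $0$ lies in arbitrarily small intervals whose endpoints are not in this frontier. The orbits in $\D K$ through such an interval form a compact open subset of $\D K$. This will give (1).

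Let now $y\notin Z$ be close to $0$, say $y>0$. If $y\neq p(y)$, there is no fixed point between these two points, and hence no point of $Z$. So $w(y)$ is always defined. Let $y'$ be the largest fixed point in $[0,y]$. The interval $(y',y]$ contains no frontier point of $Z$, so it misses $Z$ and $w$ is constant on it. If $y'\notin Z$, then $v$ is a non-zero periodic solution of \eqref{eq-linear} along the closed orbit through $y'$, and $w(y)=w(y')=\rho(y')$. If $y'\in Z$, then $w(y)=\rho(y')$ by Lemma \ref{lem-dichotomy}. The case $y<0$ is the same. Since $\rho$ is continuous and $w$ takes integer values, we deduce that
$$w(y)=\rho(0)\qquad\text{for all }y\notin Z\text{ close enough to }0.$$

Take for $A$ the region between two graphs over the $t$-circle, one on each side of $\gamma$ and close to it, each of which is either a closed orbit in $\D K$ or disjoint from $\D K$. Then (1) holds. Every component of $A\setminus K$ is an annulus between two graphs, of which the one nearer to $\gamma$ is a closed orbit of $W$. This annulus thus contains a loop $\Gamma_0(y)$, which generates its fundamental group, and (2) follows.
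\end{proof}

\section{}
We turn to the proof of Theorem \ref{sat1}. The zeros of $X$ in $U$ form a compact set. By the finite intersection property we can therefore assume that $\mathcal F$ is finite. Let $\fg$ be its linear span. We suppose that $\fg$ has no common zero in $U$, and will prove that $\Ind(X,U)=0$.

After a small perturbation within $\fg$, which does not change the index, $X$ satisfies the conclusions of Lemma \ref{lem-generic}. Let $K$ be the compact set of zeros of $X$ in $U$. For $x\in K$ the space $L_x=\fg(x)$ is a line, and these lines form a continuous line field $L$ on $K$. Shrink $U$ so that $L$ extends continuously to it, and pass to a finite cover on which both $U$ and $L$ are orientable. This multiplies the index by a positive integer and preserves the conclusions of Lemma \ref{lem-generic}, which are local. We will shrink $U$ around $K$ further whenever it is convenient.

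Choose a smooth 1-form $\theta$ which is positive on $L$, and set $f=\theta(X)$. At $x\in K$ we have $d_xf=\theta\circ D_xX$. This covector is non-zero by Lemma \ref{lem-generic}(1), and it vanishes on $L_x$ by \eqref{eq-kernel}. We can thus assume that $\theta\wedge df$ has no zeros in $U$. Then
$$S=f^{-1}(0)$$
is a smooth oriented surface which contains $K$. Complete $\theta$ and $\zeta_2=df$ to a positive coframe $(\theta,\zeta_1,\zeta_2)$ and consider the map
$$\Phi=(\zeta_1(X),\zeta_2(X)):S\to\BR^2,$$
whose zero set is $K$. The index of $X$ is the degree at $0$ of $(f,\zeta_1(X),\zeta_2(X))$. To compute it we count the preimages of $(0,u)$, where $u$ is a small regular value of $\Phi$. We get that, for every compact subsurface $N\subset S$ containing $K$ in its interior,
\begin{equation}\label{eq-index}
\Ind(X,U)=\pm\big(\text{total winding number of }\Phi\text{ along }\D N\big).
\end{equation}

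Near each point of $K$ there is some $Y\in\fg$ with $\theta(Y)>0$. Patch the vector fields $Y/\theta(Y)$ together with a partition of unity and project the result to $TS$. We obtain a smooth vector field $T$ on $S$ which spans $L$ along $K$. Its orbits through points of $K$ are locally reparametrized orbits of elements of $\fg$. Hence $K$ is invariant under $T$, and so is its frontier $\D K$ in $S$.
\medskip

\noindent{\bf Claim 1.} {\em Near each closed orbit $\gamma\subset K$ of $T$ there are coordinates in which we have the model of Section 3, with the same sets $S$ and $K$. For loops in $S\setminus K$ close to $\gamma$, the winding numbers of $v$ and $\Phi$ agree up to a sign which depends only on $\gamma$.}

\begin{proof}[Proof of Claim 1]
Take $Y\in\fg$ with $\theta(Y)>0$ at one point of $\gamma$. The zero set of $Y$ is invariant under all local flows of $\fg$, so $Y$ has no zero on $\gamma$, and $\theta(Y)>0$ near $\gamma$. There we set
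$$s=\frac{\theta(X)}{\theta(Y)},\qquad V=X-sY.$$
Then $V$ is a section of $\ker\theta$, the function $s$ is a submersion with zero level $S$, and $V=X$ on $S$. From $[Y,V]=-Y(s)Y$ and $\theta(V)=0$ we get $0=(\mathcal L_Y\theta)(V)-Y(s)\theta(Y)$, that is
\begin{equation}\label{eq-drift}
Y(s)=\frac{(\mathcal L_Y\theta)(V)}{\theta(Y)}.
\end{equation}

Since $S$ is orientable, $s$ is part of a coordinate system $(t,y,s)$ in which $\gamma=\BR/\BZ\times\{0\}$ and $Y(t)>0$. Define $b$ and $v$ by
$$\frac Y{Y(t)}=\D_t+b,\qquad v=V-V(t)\,(\D_t+b).$$
Both are vector fields without $\D_t$-component, and both vanish on $\gamma$. The map $V\mapsto v$ is the projection along $Y$ from $\ker\theta$ to $\ker dt$. So $v$ is the expression of $V$ in a trivialization of $\ker\theta$. The bracket $[\D_t+b,v]$ is a multiple of $Y$, because $X$ and $Y$ commute, and it has no $\D_t$-component. Hence it vanishes, which is the first equation in \eqref{eq-model}. The second one follows from \eqref{eq-drift}, as $b_2=Y(s)/Y(t)$. The zeros of $v$ on the level $\{s=\sigma\}$ are precisely the zeros of $X-\sigma Y$. Therefore the zero set of $v$ in $S$ is $K$, and (P) follows from Lemma \ref{lem-generic}(2).

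Finally, on $S$ the maps $v$ and $\Phi$ express the same section of $\ker\theta$ in two trivializations. Along $\gamma$ their second coordinates are $ds$ and $df=\theta(Y)\,ds$. The transition matrix is thus triangular along $\gamma$, and so it is homotopic to a constant near $\gamma$. The assertion about winding numbers follows.
\end{proof}

Inside $K$ the orbits of $T$ agree with those of the vector field $W$ of the model. For each closed orbit $\gamma\subset K$ we fix a thin annulus $A_\gamma$ as in Proposition \ref{prop-annulus}, and we write $\rho_\gamma$ for the number $\rho(0)$ which appears there. We say that $\gamma$ is {\em isolated} if it is open in $K$, and in that case we take $A_\gamma$ so thin that $A_\gamma\cap K=\gamma$.
\medskip

\noindent{\bf Claim 2.} {\em Every orbit in $\D K$ is closed.}

\begin{proof}[Proof of Claim 2]
The set $\D K$ is compact, invariant and nowhere dense in $S$. By Lemma \ref{lem-schwartz}, the closure of any orbit in $\D K$ contains a closed orbit $\gamma$. The given orbit then meets $A_\gamma\cap\D K$, and it is closed by Proposition \ref{prop-annulus}(1).
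\end{proof}

\noindent{\bf Claim 3.} {\em If a closed orbit $\gamma\subset K$ is not isolated, then $\rho_\gamma=0$.}

\begin{proof}[Proof of Claim 3]
We use the notation from the proof of Claim 1. Since the zero set of $v$ is invariant under $W$, for every $t$ the function $v(t,\cdot,0)$ has zeros $y\neq0$ arbitrarily close to $0$. So $\D_yv=0$ along $\gamma$, and of course also $\D_tv=0$ there. As $V=X$ on $S$, this says that $D_xX$ vanishes on $T_xS$ for $x\in\gamma$. Thus $D_xX$ has rank at most one, and by Lemma \ref{lem-generic}(1) its image is the line spanned by $Y(x)$. On the other hand
$$D_xX=D_xV+Y(x)\otimes d_xs,$$
and $D_xV$ takes values in $\ker\theta$, which is transverse to $Y$. It follows that $D_xV=0$, that is $Dv=0$ along $\gamma$. By \eqref{eq-model} and \eqref{eq-linear}, the second row of $H$ vanishes along $\gamma$. The equation $\dot\xi=H\xi$ has therefore a non-zero solution which stays on the first coordinate axis, and its rotation number is $0$.
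\end{proof}

We can now evaluate \eqref{eq-index}. By Claim 2 and Proposition \ref{prop-annulus}(1), the compact set $\D K$ is covered by finitely many compact open subsets $F_1,\dots,F_n$, where $F_i\subset A_{\gamma_i}$ for some closed orbit $\gamma_i$. Removing from each $F_i$ the earlier ones, we make them disjoint. Choose pairwise disjoint open subsets $O_i$ of $S$ with $F_i\subset O_i\subset A_{\gamma_i}$, and then a compact subsurface $N$ with
$$K\subset\interior N,\qquad N\subset\interior K\cup O_1\cup\dots\cup O_n,$$
where interiors are taken in $S$. Each component of $\D N$ is a loop disjoint from $K$, and so it lies in exactly one $O_i$. If it goes $d$ times around $A_{\gamma_i}$, then by Claim 1 and Proposition \ref{prop-annulus}(2) it contributes $\pm d\rho_{\gamma_i}$ to \eqref{eq-index}, with a sign which depends only on $i$.

If $\gamma_i$ is not isolated, each of these contributions is zero by Claim 3. If $\gamma_i$ is isolated, then $O_i$ is disjoint from $\interior K$ as well as from the other $O_j$. Hence $N\cap O_i$ is a union of components of $N$. Its boundary is null-homologous in $A_{\gamma_i}$, so the numbers $d$ add up to zero and the contributions cancel. Altogether $\Ind(X,U)=0$, and Theorem \ref{sat1} is proved.\qed
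\medskip

We end with a word on higher dimensions. The proof of Lemma \ref{lem-generic} works on any $n$-manifold, with the bound $\dim\fg(x)\le n/2$; compare \cite{MT}. The rest of the argument depends on $S$ being a surface. Already for $n=4$ we would have to deal with a flow on a 3-manifold, whose minimal sets need not be closed orbits, and our method does not decide whether Bonatti's theorem on 4-manifolds holds for smooth vector fields.

\end{document}
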